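\documentclass[10pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Ham}{\operatorname{Ham}_c(\rr^2)}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{The spectral metric and stability of discrete braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Abstract}
Topological entropy is lower semicontinuous for Viterbo's spectral metric on compactly supported Hamiltonian diffeomorphisms of the plane, and pseudo-Anosov braids of non-degenerate fixed points are stable in that metric. The proof writes a diffeomorphism as a product of positive twist maps and shows that its spectral invariants are attained on families of discretized strands with optimal crossing numbers. The same model shows that the formula of Humili\`ere, Le Roux and Seyfaddini for spectral invariants does not extend to non-autonomous Hamiltonians.

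\section{Prelude}
Let $\Ham$ be the group of time-1 maps of the systems
\[
\dot x=-\partial_yH(t,x,y),\qquad \dot y=\partial_xH(t,x,y),
\]
where $H$ is smooth and compactly supported. To $F\in\Ham$ Viterbo \cite{Vi} assigns two \emph{spectral invariants} $c_-(F)\le 0\le c_+(F)$. Their difference $\gamma(F)=c_+(F)-c_-(F)$ is a conjugation invariant norm, and $\gamma(F'F^{-1})$ is the \emph{spectral metric}. Throughout, (co)homology has coefficients in $\zz_2$.

We study a \emph{stability} problem: do the braids formed by periodic points of $F$, and the entropy that they force, survive perturbations of small spectral norm? We show in Section \ref{sec:main} that pseudo-Anosov braids of non-degenerate periodic points do, and deduce that
\[
\gamma(F_nF^{-1})\to0\quad\Longrightarrow\quad \liminf_{n\to\infty}\htop(F_n)\ge\htop(F)
\]
for every $F\in\Ham$.

Lower semicontinuity of entropy is known for finer topologies. For the $C^0$-topology it goes back to Nitecki \cite{Ni}, in combination with Katok's horseshoes. For Hofer's metric it is due to Alves and Meiwes \cite{AM}, cf.\ also \cite{Hu,Gr}. On closed surfaces Alves, Meiwes and Sohn \cite{AMS} recently proved braid stability for a distance introduced by Connery-Grigg \cite{CG}. That distance dominates the spectral metric, and is defined by admitting only Floer cycles with good braiding properties. For the spectral metric itself the problem was, to our knowledge, open on every surface. The difficulty is that $\gamma$ is defined by \emph{arbitrary} cycles, whose strands may link in any way.

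Our starting point is the idea of Czechowski and Vandervorst \cite{CV}. Inserting quarter turns writes any symplectomorphism as a product of positive twist maps, so that orbits become discretized braids and the action generates a parabolic flow in the sense of \cite{GVV}. Twist decompositions and the associated linking filtration originate with Le Calvez \cite{LC1,LC2}. The new ingredient is Proposition \ref{prop:sheet}: \emph{restricting to cycles with controlled crossing numbers costs no action}. We prove it by resolving the crossings between pairs of strands of a minimal cycle. A one-dimensional precursor of this argument is the uncrossing of Bienstock and Seymour \cite{BS}. Example \ref{exm:N} shows that the unlinked sets of \cite{HLS} cannot serve the same purpose.

The method needs global twist coordinates. It covers the plane, and hence the open disc, but we make no claim for closed surfaces.

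\section{Mapping classes and entropy}
Let $B$ be an ordered set of $k$ fixed points of $F\in\Ham$. A compactly supported isotopy from the identity to $F$ traces out a pure braid. Its conjugacy class in the pure braid group is independent of the isotopy and is denoted by $\beta(F,B)$. The center of the pure braid group is generated by the clockwise full twist $\square$. A braid is \emph{pseudo-Anosov}, with dilatation $\lambda$, if its mapping class in the punctured disc is. Such a braid is neither reducible nor central, and multiplication by $\square$ does not affect the property.

\begin{prop}\label{prop:entropy}
Let $F\in\Ham$.
\begin{enumerate}
\item[(i)] If $\beta(F,B)$ is pseudo-Anosov with dilatation $\lambda$, then $\htop(F)\ge\log\lambda$.
\item[(ii)] If $0<h<\htop(F)$, then some iterate $F^N$ has a finite set $B$ of hyperbolic fixed points such that $\beta(F^N,B)$ is pseudo-Anosov with $\log\lambda>Nh$.
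\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is classical \cite{FLP}. By \cite[App.\ B]{AM}, which builds on work of Katok and of Franks and Handel, there is a finite union of hyperbolic periodic orbits such that $F$ acts on the fundamental group of its complement with growth rate larger than $h$. Let $N$ be a common period. The braid of $F^N$ is pure, and its Nielsen--Thurston decomposition has a pseudo-Anosov component with $\log\lambda>Nh$. Keep one periodic point in each hole or puncture of this component.
\end{proof}

\section{Braid classes}

\subsection{Crossing numbers}
A \emph{strand} is an element of $E=E_d=\rr^{\zz/d\zz}$, $d\ge3$. For a sign vector $\epsilon\in\{\pm1\}^{\zz/d\zz}$ let $Z(\epsilon)$ be the set of edges $\{j,j+1\}$ with $\epsilon_j\ne\epsilon_{j+1}$. For $\delta\in E$ let $\ell^-(\delta)$ and $\ell^+(\delta)$ be the minimum and the maximum of the even number $|Z(\epsilon)|$ over all $\epsilon$ with $\epsilon_j\delta_j\ge0$ for all $j$. The function $\ell^-$ is lower semicontinuous and $\ell^+$ is upper semicontinuous.

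We call $\delta$ \emph{transverse} if $\ell^-(\delta)=\ell^+(\delta)$, and then write $\ell(\delta)$ for the common value. Equivalently, $\delta_j=0$ implies $\delta_{j-1}\delta_{j+1}<0$. We use the classical oscillation theorem for periodic Jacobi matrices, cf.\ \cite{LC1,LC2}.

\begin{lem}\label{lem:sturm}
Let $J$ be a symmetric matrix with $J_{j,j+1}<0$ for all $j\in\zz/d\zz$, and with $J_{ij}=0$ unless $i-j\in\{0,\pm1\}$. Then $E=\bigoplus_{0\le l\le d/2}E^l(J)$, where the summands are $J$-invariant, of dimension $1$ for $l=0$ and $l=d/2$, and of dimension $2$ otherwise. The eigenvalues on $E^l(J)$ are strictly smaller than those on $E^{l+1}(J)$. Every non-zero $\delta\in\bigoplus_{p\le l\le q}E^l(J)$ satisfies $2p\le\ell^-(\delta)\le\ell^+(\delta)\le2q$.
\end{lem}

\subsection{Discretized braids}
A \emph{discretized braid} is a tuple $\mathbf x=(x^1,\dots,x^k)$ of strands whose differences are all transverse, cf.\ \cite{GVV}. To a strand $x$ we associate a loop in $\rr^2$. For $j=0,\dots,d-1$, turn the point $(x_{j-1},x_j)$ clockwise about the origin to $(x_j,-x_{j-1})$, and then move it vertically at constant speed to $(x_j,x_{j+1})$.

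By transversality the loops of a discretized braid do not collide. They define a conjugacy class of pure braids $\beta(\mathbf x)$, which is locally constant in $\mathbf x$ and invariant under translation and positive scaling. The strands $x^\mu$ and $x^\nu$ wind $\frac12\ell(x^\mu-x^\nu)$ times clockwise about each other.

\begin{lem}\label{lem:braids}
\begin{enumerate}
\item[(i)] Let $\Pi\subset E$ be a straight line or a topological plane in which distinct points have transverse differences. If $\mathbf x$ is a tuple of distinct points of $\Pi$, then $\beta(\mathbf x)$ is a power of $\square$.
\item[(ii)] Let discretized braids $\mathbf x_n$ with $\beta(\mathbf x_n)=\beta$ converge to a tuple in which some, but not all, strands coincide, and in which distinct strands have transverse differences. Then $\beta$ is reducible.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The construction gives a loop of embeddings $\Pi\to\rr^2$. For a line these are affine, and the claim is clear. For a plane, moving $\mathbf x$ along loops of configurations in $\Pi$ shows that $\beta(\mathbf x)$ commutes with every pure braid.

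(ii) For large $n$ a cluster of at least $2$ and at most $k-1$ points travels inside a small disc that contains no other points. The boundary of this disc is a reducing curve.
\end{proof}

\section{The variational formulation}

\subsection{Twist decompositions}
Write $F\in\Ham$ as $G_m\circ\dots\circ G_1$, with $G_i\in\Ham$ close to the identity in $C^1$, and let $R(x,y)=(y,-x)$. Following \cite{CV}, we replace $G_i$ by the four factors $R\circ R\circ R\circ(R\circ G_i)$. This gives $F=F_{d-1}\circ\dots\circ F_0$ with $d=4m$ and $F_{d-1}=R$.

Each factor is a positive twist map. Thus $F_j(x,y)=(X,Y)$ is equivalent to $y=-\partial_1h_j(x,X)$ and $Y=\partial_2h_j(x,X)$, where
\begin{equation}\label{eq:h}
h_j(x,X)=-xX+p_j(x,X),\qquad p_j\in C_c^\infty(\rr^2),\qquad \partial_1\partial_2h_j<0.
\end{equation}
For the factors $R$ we have $p_j=0$.

\subsection{The discrete action}
A \emph{discrete action} is a function on $E_{4m}$ of the form $W(x)=\sum_jh_j(x_j,x_{j+1})$, with $h_j$ as in \eqref{eq:h}. It differs from
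\[
Q(x)=-\sum_jx_jx_{j+1}=\tfrac12\langle Ax,x\rangle
\]
by a function that is bounded together with its derivatives. The eigenvalue of $A$ on $E^l(A)$ is $-2\cos(2\pi l/d)$. Hence the negative, null and positive spaces of $Q$ are
\[
V^-=\bigoplus_{l<m}E^l(A),\qquad V^0=E^m(A),\qquad V^+=\bigoplus_{l>m}E^l(A).
\]
Put $V=V^-\oplus V^0$ and $r=\dim V=2m+1$. We write $x^+$ for the component of $x$ in $V^+$. Elements of $V^0$ satisfy $x_{j+2}=-x_j$.

The downward gradient flow $\Phi^t$ of $W$ is complete and parabolic. The comparison principle for such flows \cite{MS,GVV,LC1} states that
\begin{equation}\label{eq:comp}
\ell^+(\Phi^tx-\Phi^ty)\le\ell^-(\Phi^sx-\Phi^sy)\qquad\text{for } x\ne y,\ s<t.
\end{equation}
In particular, distinct critical points have transverse differences. Both \eqref{eq:comp} and the applicability of Lemma \ref{lem:sturm} to Hessians persist if functions of the single coordinates $x_j$ are added to $W$.

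For the action of a decomposition of $F$, the assignment $x\mapsto(x_0,-x_{-1})$ is a bijection from critical points to fixed points, and it respects non-degeneracy.

\begin{lem}\label{lem:dict}
If the critical points $\mathbf b=(b^1,\dots,b^k)$ correspond to the set $B$, then $\beta(\mathbf b)=\beta(F,B)\,\square^m$.
\end{lem}

\begin{proof}
The equation $\partial_jW=0$ defines a diffeomorphism $T_j\colon(x_{j-1},x_j)\mapsto(x_j,x_{j+1})$. It equals $R$ followed by a compactly supported map that is increasing on each vertical line. The loops of the $b^\mu$ are therefore trajectories of an isotopy of the plane that makes $m$ clockwise turns near infinity. This isotopy ends at $T_{d-1}\circ\dots\circ T_0$, which is $F$ in the coordinates $(x_{-1},x_0)=(-y,x)$.
\end{proof}

\subsection{Spectral invariants}
On a sublevel set of $W$ the orthogonal projection to $V$ is proper. A locally finite $r$-cycle in such a set is \emph{spanning} if it projects to $V$ with degree $1$ modulo $2$. Set
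\[
c_+(W)=\inf\bigl\{a \mid \{W<a\}\text{ contains a spanning cycle}\bigr\}.
\]
For $\bar x_j=(-1)^jx_j$ the function $\bar W(x)=-W(\bar x)$ is again a discrete action, and we set $c_-(W)=-c_+(\bar W)$. If $W$ comes from a decomposition of $F$, these numbers are Viterbo's invariants $c_\pm(F)$, cf.\ Appendix \ref{app}.

\section{Sheets of strands}

\begin{defn}
A \emph{lower sheet} is the graph $\Gamma$ of a bounded continuous map $V\to V^+$ such that $\ell^+(u-v)\le2m$ for all distinct $u,v\in\Gamma$. An \emph{upper sheet} is the graph $\Gamma'$ of a bounded continuous map $V^0\oplus V^+\to V^-$ such that $\ell^-(u-v)\ge2m$ for all distinct $u,v\in\Gamma'$.
\end{defn}

A lower sheet on which $W$ is bounded above is a spanning cycle, so $\sup_\Gamma W\ge c_+(W)$. This bound is attained.

\begin{prop}\label{prop:sheet}
Every discrete action $W$ has a lower sheet on which $W\le c_+(W)$, and an upper sheet on which $W\ge c_-(W)$.
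\end{prop}

Since $\ell^\pm(\bar\delta)=4m-\ell^\mp(\delta)$, the second assertion is the first one for $\bar W$. We prove the first after two preparations.

\subsection{Resolution of crossings}
For a sign vector $\epsilon$ define the chamber
\[
\mathcal O_\epsilon=\{(u,v)\in E\times E\mid\epsilon_j(u_j-v_j)\ge0\text{ for all }j\}.
\]
Let $\varrho_{\epsilon\epsilon'}\colon\mathcal O_\epsilon\to\mathcal O_{\epsilon'}$ exchange $u_j$ and $v_j$ at the sites where $\epsilon_j\ne\epsilon'_j$. We call $(u',v')=\varrho_{\epsilon\epsilon'}(u,v)$ a \emph{resolution} of $(u,v)\in\mathcal O_\epsilon$ if $Z(\epsilon')\subset Z(\epsilon)$ and $|Z(\epsilon')|\le2m$, and if moreover $\epsilon'=\pm\epsilon$ whenever $|Z(\epsilon)|\le 2m$. This is a closed relation, with the following properties.
\begin{enumerate}
\item[(R1)] $|u'-v'|=|u-v|$ and $\ell^-(u'-v')\le2m$.
\item[(R2)] If $u=v$, or if $\ell^+(u-v)\le2m$, then $\{u',v'\}=\{u,v\}$.
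\item[(R3)] $f(u')+f(v')\le f(u)+f(v)$, where $f$ is a discrete action plus any sum of functions of single coordinates.
\end{enumerate}
To see (R3), note that only the edges in $Z(\epsilon)\setminus Z(\epsilon')$ contribute to the difference. On each of them a crossing pair of segments is replaced by a non-crossing pair. This does not increase the sum of the two values of $h_j$, because $\partial_1\partial_2h_j<0$.

No single resolution depends continuously on $(u,v)$, but a suitable sum of resolutions does, modulo $2$.

\begin{lem}\label{lem:res}
Let $\sigma$ be a polyhedral $r$-chain in $E$. There is a polyhedral $2r$-chain $P$ in $E\times E$ such that:
\begin{enumerate}
\item[(i)] every point of $P$ is a resolution of a point of $\sigma\times\sigma$;
\item[(ii)] every point of $\partial P$ is a resolution of a point of $\partial\sigma\times\sigma$;
\item[(iii)] for every point $(u',v')$ of the chain $P+\sigma\times\sigma$ there are $u,v\in\sigma$ with $\ell^+(u-v)>2m$ and $|u-v|=|u'-v'|$.
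\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha(p,q)\in\zz_2$ be the coefficient of $t^{m-q}$ in the power series $(1+t)^{m-p}$. Then
\begin{equation}\label{eq:pascal}
\alpha(p,q)=\alpha(p+1,q)+\alpha(p+1,q+1).
\end{equation}
Moreover $\alpha(p,q)=0$ for $q>m$, and for $q\le p\le m$ we have $\alpha(p,q)=1$ exactly when $q=p$. Put
\[
a(\epsilon,\epsilon')=\alpha\bigl(\tfrac12|Z(\epsilon)|,\tfrac12|Z(\epsilon')|\bigr)\quad\text{if }Z(\epsilon')\subset Z(\epsilon),
\]
and $a(\epsilon,\epsilon')=0$ otherwise. For a polytope $\Delta\subset\mathcal O_\epsilon$ define
\[
\mathcal R\Delta=\sum_{\epsilon'}a(\epsilon,\epsilon')\,\varrho_{\epsilon\epsilon'}(\Delta).
\]

We claim that $\mathcal R\Delta$ does not depend on the chamber containing $\Delta$. It suffices to treat $\Delta\subset\mathcal O_\epsilon\cap\mathcal O_{\epsilon^j}$, where $\epsilon^j$ is $\epsilon$ with the sign at $j$ reversed. Since $u_j=v_j$ on $\Delta$, we must show that
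\begin{equation}\label{eq:wall}
a(\epsilon,\epsilon')+a(\epsilon,\epsilon'^j)=a(\epsilon^j,\epsilon')+a(\epsilon^j,\epsilon'^j).
\end{equation}
Reversing the sign at $j$ toggles the two edges $e,e'$ adjacent to $j$. Both sides vanish unless $Z(\epsilon')\setminus\{e,e'\}\subset Z(\epsilon)$, so assume this.

If $Z(\epsilon)$ contains exactly one of $e,e'$, then $|Z(\epsilon^j)|=|Z(\epsilon)|$, and each side consists of the same single term. Otherwise we may assume that $Z(\epsilon)$ contains neither edge and $Z(\epsilon^j)$ contains both. If $Z(\epsilon')$ contains exactly one of them, then \eqref{eq:wall} reads $0=2\alpha$. If it contains neither or both, then \eqref{eq:wall} is \eqref{eq:pascal}. This proves the claim, and it follows that $\mathcal R$ is a chain map on polyhedral chains.

Let $s(u,v)=(v,u)$. Then $\mathcal Rs=\mathcal R$, and $\mathcal R=1+s$ on the chambers with $|Z(\epsilon)|\le2m$. Subdivide $\sigma\times\sigma$ along the chambers, invariantly under $s$. An $s$-invariant cell lies in the diagonal, so it has dimension at most $r<2r-1$. Hence $\sigma\times\sigma=(1+s)P'$, where $P'$ contains one top cell from each $s$-orbit.

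We have $(1+s)\partial P'=(1+s)(\partial\sigma\times\sigma)$. So the $(2r-1)$-chain $\partial P'+\partial\sigma\times\sigma$ is $s$-invariant. It is therefore of the form $(1+s)D$, and $\mathcal R$ annihilates it. Put $P=\mathcal RP'$. Then (i) holds, the identity $\partial P=\mathcal R(\partial\sigma\times\sigma)$ gives (ii), and the identity $P+\sigma\times\sigma=(\mathcal R+1+s)P'$ gives (iii).
\end{proof}

\subsection{A minimal attractor}
Fix $a>c_+(W)$ and a small $\theta>0$. Choose $\xi\in E$ with $|\xi|\le\theta$ such that
\[
f(x)=W(x)-\theta|x|^2+\langle\xi,x\rangle
\]
is a Morse function with distinct critical values. In this subsection $\Phi^t$ is the downward gradient flow of $f$.

The quadratic part of $f$ is negative definite on $V$ and positive definite on $V^+$, and the remainder has bounded gradient. So $f$ satisfies the Palais--Smale condition and has finitely many critical points. There is a constant $C_0$, independent of $\theta$, such that $|x^+|\le C_0$ on all unstable manifolds, and every compact set eventually flows into $\{|x^+|<C_0+1\}$.

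Unit vectors near $V$ have $\ell^+\le2m$. Hence there is a constant $C_1$ such that
\begin{equation}\label{eq:tube}
|u^+|,|v^+|\le C_0+1\ \text{ and }\ \ell^+(u-v)>2m\quad\Longrightarrow\quad|u-v|\le C_1.
\end{equation}
Choose $q_1,q_2\in V$ with $|q_1-q_2|>C_1$. Then choose $L$ so large that $f>-L$ on the planes $q_i+V^+$ and at all critical points, and put $E_\infty=\{f<-L\}$. We have $H_r(E,E_\infty)=\zz_2$, and the generator is detected by its intersection number with either plane.

A set $Y$ of critical points is \emph{closed} if every flow line that starts at a point of $Y$ and converges also ends in $Y$. For such $Y$ put
\[
U(Y)=\bigcup_{y\in Y}W^u(y),\qquad O(Y)=E\setminus\bigcup_{y\notin Y}W^s(y).
\]
Compactness of flow lines up to breaking shows that $U(Y)$ is closed and $O(Y)\supset E_\infty$ is open. It also shows that, for any $L'$, each compact subset of $O(Y)$ eventually flows into the union of $\{f<-L'\}$ and any given neighborhood of $U(Y)$.

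Say that $Y$ \emph{spans} if $H_r(O(Y),E_\infty)\to H_r(E,E_\infty)$ is onto. Since $f\le W+\theta/4$, a spanning cycle in $\{W<a\}$ shows that the set of critical points with $f<a+\theta/4$ spans.

Number the critical points by increasing value of $f$, and give the $i$-th one weight $2^i$. From now on $Y$ is the closed spanning set of least total weight, and $U=U(Y)$. Then $f<a+\theta/4$ on $U$.

Flowing a cycle and approximating it polyhedrally yields, for any $L'\ge L$, a sequence of polyhedral chains $\sigma_n\subset O(Y)$ with these properties:
\begin{itemize}
\item $\sigma_n$ represents the generator of $H_r(E,E_\infty)$, and $\partial\sigma_n\subset\{f<-L'\}$;
\item $|x^+|\le C_0+1$ and $f\le M:=\max_Yf+1$ on $\sigma_n$;
\item $\sigma_n\cap\{f\ge-L'\}$ lies within distance $1/n$ of $U$.
\end{itemize}

Call $x\in Y$ \emph{maximal} if no non-constant flow line in $U$ ends at $x$. In that case
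\[
Y_x=(Y\setminus\{x\})\cup\{y\text{ critical}\mid f(y)<f(x)\}
\]
is closed, and
\begin{equation}\label{eq:out}
p\notin O(Y_x)\quad\Longrightarrow\quad f(p)\ge f(x),\ \text{ and }p=x\text{ if }f(p)=f(x)\text{ or }p\in U.
\end{equation}

\begin{lem}\label{lem:max}
A maximal point $x$ has Morse index $r$, and there is a class $\tau_x\in H^r(E,O(Y_x))$ that restricts to the generator of $H^r(E,E_\infty)$.
\end{lem}

\begin{proof}
The set $Y_x$ has smaller weight than $Y$, so it does not span. Hence the generator of $H_r(E,E_\infty)$ has non-zero image in $H_r(E,O(Y_x))$, which gives $\tau_x$. This image comes from $H_r(O(Y_x\cup\{x\}),O(Y_x))$, because $Y$ spans. By the Thom isomorphism for $W^s(x)$, the latter group vanishes unless $x$ has index $r$.
\end{proof}

\begin{lem}\label{lem:chord}
If $y\in Y$ and $p,q\in W^u(y)$ are distinct, then $\ell^+(p-q)\le2m$.
\end{lem}

\begin{proof}
Suppose first that $y$ has index at most $r$. By Lemma \ref{lem:sturm}, the unit tangent vectors of $W^u(y)$ at $y$ have $\ell^+\le2m$. The same then holds for chords of a small local unstable manifold, and by \eqref{eq:comp} for all chords of $W^u(y)$.

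Next let $p\in W^u(y)$ flow to a critical point $y'\ne y$. The normalized chords $\Phi^tp-\Phi^{t+1}p$ accumulate, as $t\to\infty$, on a vector in the stable subspace at $y'$ with $\ell^-\le2m$. By Lemma \ref{lem:sturm}, $y'$ has index less than $r$. Starting from the maximal points, we find by induction that all points of $Y$ have index at most $r$.
\end{proof}

\begin{lem}\label{lem:key}
For all distinct $p,q\in U$ we have $\ell^+(p-q)\le2m$.
\end{lem}

\begin{proof}
Call a pair of distinct points $p,q\in U$ \emph{bad} if $\ell^+(p-q)>2m$, and suppose that bad pairs exist.

\emph{Step 1: the highest bad pair.} By Lemma \ref{lem:chord} the points of a bad pair have distinct backward limits $y,y'$. These form a bad pair, by \eqref{eq:comp} and upper semicontinuity. If $y$ is not maximal, then a nearby point on a flow line in $U$ ending at $y$ forms a bad pair with $y'$, because $y-y'$ is transverse. This pair has a larger value of $f(p)+f(q)$. The same applies to $y'$. As $Y$ is finite, the maximum $S$ of $f(p)+f(q)$ over bad pairs is attained at two maximal points $x\ne y$. Note that $\ell^-(x-y)>2m$.

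\emph{Step 2: the resolved square.} Take $L'\ge\max(L,\,2L+M,\,M-S)$, and let $P_n$ be the chain given by Lemma \ref{lem:res} for $\sigma_n$. By (R3) we have $f(u)+f(v)<-2L$ on $\partial P_n$. So $P_n$ is a cycle relative to $(E_\infty\times E)\cup(E\times E_\infty)$, as is $\sigma_n\times\sigma_n$.

The $2r$-th homology of this pair is $\zz_2$, detected by intersection with $(q_1+V^+)\times(q_2+V^+)$. By \eqref{eq:tube} and Lemma \ref{lem:res}(iii), the chain $P_n+\sigma_n\times\sigma_n$ misses this set. Hence $P_n$ is homologous to $\sigma_n\times\sigma_n$, and
\[
\langle\tau_x\times\tau_y,P_n\rangle=1.
\]
Consequently $P_n$ contains a point $(u'_n,v'_n)$ with $u_n'\notin O(Y_x)$ and $v_n'\notin O(Y_y)$.

\emph{Step 3: the limit.} The pair $(u_n',v_n')$ is a resolution of some $(u_n,v_n)\in\sigma_n\times\sigma_n$. By (R3) and \eqref{eq:out} we have $f(u_n)+f(v_n)\ge S$, so both points lie in $\{f\ge-L'\}$. The set $U\cap\{f\ge -L'-1\}$ is compact. Passing to a subsequence, we obtain $(u,v)\in U\times U$ and a resolution $(u',v')$ of it with $u'\notin O(Y_x)$ and $v'\notin O(Y_y)$.

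If $(u,v)$ is not bad, then $u',v'\in U$ by (R2). If it is bad, then $f(u')+f(v')\le S=f(x)+f(y)$ by (R3). In both cases \eqref{eq:out} gives $(u',v')=(x,y)$. This contradicts (R1), since $\ell^-(x-y)>2m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sheet}]
The closed cone $\{\ell^-\le2m\}$ meets $V^+$ only in $0$. By Lemma \ref{lem:key}, $U$ is therefore the graph of a Lipschitz map from a subset of $V$ to $V^+$. The Lipschitz constant depends only on $m$, and the map is bounded by $C_0$.

Given $q\in V$, take $L'$ so large that $f>-L'$ on $q+V^+$. Every $\sigma_n$ then meets this plane, and hence so does $U$. So $U$ is a graph over all of $V$.

Let $\theta\to0$ and $a\to c_+(W)$. A subsequence of these graphs converges locally uniformly to a bounded Lipschitz graph $\Gamma_0$. On it $W\le c_+(W)$, and its chords have $\ell^-\le2m$.

Let $\Gamma$ be the image of $\Gamma_0$ under the time-1 map of the downward gradient flow of $W$. Then $W\le c_+(W)$ on $\Gamma$, and its chords have $\ell^+\le2m$ by \eqref{eq:comp}. The time-1 map differs from $e^{-A}$ by a bounded map. So $x^+$ is bounded on $\Gamma$, and $\Gamma$ projects onto $V$ by a degree argument. Thus $\Gamma$ is a lower sheet.
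\end{proof}

\section{Braiding of flow lines}
Long flow lines in a braid class need not produce fixed points in that class, since strands may collapse or escape to infinity. For pseudo-Anosov braids neither happens.

\begin{prop}\label{prop:compact}
Let $W$ be a discrete action and $\beta$ a pseudo-Anosov braid. Suppose that for every $T$ there are $k$ flow lines that form a discretized braid of type $\beta$ throughout an open time interval of length $T$. Suppose also that $W$ decreases along them by at most a constant independent of $T$. Then there is a tuple $\mathbf b$ of critical points with $\beta(\mathbf b)=\beta$.
\end{prop}

\begin{proof}
Restricting to subintervals, we find such tuples $\mathbf x_n(t)$, $|t|\le n$, along which the decrease of $W$ tends to $0$. Since $\nabla W$ is Lipschitz, $\nabla W(x_n^\mu(t))\to0$ locally uniformly in $t$. In particular the strands $x_n^\mu(0)$ stay at bounded distance from $V^0$.

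Let $\rho_n=\max_{\mu,\nu}|x^\mu_n(0)-x^\nu_n(0)|$. After passing to a subsequence, $\rho_n\to\rho\in[0,\infty]$, and the limits
\[
\delta^{\mu\nu}=\lim\rho_n^{-1}\bigl(x^\mu_n(0)-x^\nu_n(0)\bigr)
\]
exist and are not all zero. We distinguish three cases.

\emph{Case I: the strands converge and $\rho>0$.} The limits are critical points, so every non-zero $\delta^{\mu\nu}$ is transverse.

\emph{Case II: $\rho=\infty$.} Then all $\delta^{\mu\nu}$ lie in $V^0=E^m(A)$.

\emph{Case III: the strands converge to one critical point $y$, or they all tend to infinity and $\rho<\infty$.} The normalized differences converge to solutions of $\dot\delta=-J\delta$ on $\rr$. In the first situation $J$ is the Hessian of $W$ at $y$. In the second $J=A$, because a large strand at bounded distance from $V^0$ has all pairs $(x_j,x_{j+1})$ outside the supports of the $p_j$.

Let $2l$ be the crossing number of $x_n^\mu-x_n^\nu$, which is determined by $\beta$. The limit solution satisfies $\ell^-\le2l\le\ell^+$ at all times. Letting $t\to\pm\infty$ and using Lemma \ref{lem:sturm}, we see that $\delta^{\mu\nu}\in E^l(J)$.

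In all three cases the non-zero $\delta^{\mu\nu}$ are transverse. By Lemma \ref{lem:braids}(ii) none of them vanishes for $\mu\ne\nu$. So $(\delta^{\mu1})_\mu$ is a discretized braid of type $\beta$.

In Cases II and III the relations $\delta^{\mu\nu}+\delta^{\nu\kappa}=\delta^{\mu\kappa}$ force all these vectors into a single space $E^l$. Then $\beta$ is central by Lemma \ref{lem:braids}(i), which is impossible. Hence Case I holds, and the limit tuple is the required $\mathbf b$.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{thm}\label{thm:braid}
Let $B$ be a finite set of non-degenerate fixed points of $F\in\Ham$ such that $\beta(F,B)$ is pseudo-Anosov. Then there is $\eta>0$ with the following property. For every $G\in\Ham$ with $\gamma(G)<\eta$, the map $G\circ F$ has a set $B'$ of fixed points with $\beta(G\circ F,B')=\beta(F,B)$.
\end{thm}

\begin{proof}
Let $W_F$ on $E_d$ be the action of a decomposition of $F$, and let $\mathbf b=(b^\mu)$ be the critical points corresponding to $B$. Put $A_\mu=W_F(b^\mu)$ and $L_{\mu\nu}=\ell(b^\mu-b^\nu)$.

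Let $D_\mu^-$ and $D^+_\mu$ be small closed discs centered at $b^\mu$, in the directions of the negative and positive eigenspaces of the Hessian. We take them so small that $W_F\le A_\mu$ on $D^-_\mu$ and $W_F\ge A_\mu$ on $D^+_\mu$, with equality only at $b^\mu$. We also require that the difference of points in discs with indices $\mu\ne\nu$ be transverse, with crossing number $L_{\mu\nu}$. Choose $\eta>0$ with $|W_F-A_\mu|\ge\eta$ on all $\partial D_\mu^\pm$. This choice does not involve $G$.

Let $\gamma(G)<\eta$, let $W_G$ on $E_e$, $e=4m$, be the action of a decomposition of $G$, and write $c_\pm=c_\pm(G)$. From here on $V$, $V^0$ and $V^\pm$ refer to $E_e$. Let $\Gamma$ and $\Gamma'$ be the lower and upper sheets for $W_G$ given by Proposition \ref{prop:sheet}.

Concatenating the two decompositions gives a decomposition of $G\circ F$. Both of them end with the factor $R$. So the action of a concatenated strand $(x,u)\in E_{d+e}$ is
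\begin{equation}\label{eq:concat}
W(x,u)=W_F(x)+W_G(u)+(x_{-1}-u_{-1})(x_0-u_0),
\end{equation}
where $x_{-1}=x_{d-1}$ and $u_{-1}=u_{e-1}$. Let $\Phi^t$ be its downward gradient flow, and define
\begin{align*}
C_\mu&=\{(x,u)\in D_\mu^-\times\Gamma\mid x_{-1}-u_{-1}=-(x_0-u_0)\},\\
C'_\mu&=\{(x,u)\in D_\mu^+\times\Gamma'\mid x_{-1}-u_{-1}=x_0-u_0\}.
\end{align*}
By \eqref{eq:concat},
\begin{equation}\label{eq:levels}
W\le A_\mu+c_+\ \text{ on }C_\mu,\qquad W\ge A_\mu+c_-\ \text{ on }C_\mu'.
\end{equation}
Both inequalities improve by $\eta$ when $x$ lies on the boundary of its disc.

\emph{Step 1: crossing numbers.} We claim that for $\mu\ne\nu$
\begin{equation}\label{eq:laps}
\ell^-\le L_{\mu\nu}+2m\ \text{ on }C_\mu-C_\nu,\qquad\ell^+\ge L_{\mu\nu}+2m\ \text{ on }C'_\mu-C'_\nu.
\end{equation}
If $(\delta,\zeta)\in E_{d+e}$ has no zero entries, then
\[
\ell(\delta,\zeta)-\ell(\delta)-\ell(\zeta)=\tfrac12(\sgn\delta_{-1}-\sgn\zeta_{-1})(\sgn\delta_0-\sgn\zeta_0).
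\]
An element $(\delta,\zeta)$ of $C_\mu-C_\nu$ satisfies $(\delta_{-1}-\zeta_{-1})(\delta_0-\zeta_0)\le0$. It is a limit of vectors without zero entries for which this product is negative. If $\zeta\ne0$, then $\ell^+(\zeta)\le2m$, and the first inequality follows by semicontinuity. The second follows in the same way, with all inequalities reversed. If $\zeta=0$, then directly $\ell^-(\delta,0)=\ell(\delta)$ and $\ell^+(\delta,0)\ge\ell(\delta)+e-1$.

\emph{Step 2: the intersection of the sheets.} Let $g\colon V\to\Gamma$ and $g'\colon V^0\oplus V^+\to\Gamma'$ be the graph parametrizations. The map
\[
(v,w)\mapsto\bigl(g(v)-g'(w),\ g(v)_{-1},\ g(v)_0\bigr)\in E_e\times\rr^2
\]
is a bounded perturbation of a linear isomorphism, so it is proper and onto. Distinct points of $\Pi=\Gamma\cap\Gamma'$ have transverse differences with crossing number $2m$. In particular they cannot agree at two consecutive sites. Hence $u\mapsto(u_{-1},u_0)$ is a homeomorphism $\Pi\to\rr^2$.

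It follows that $C_\mu\cap C'_\mu$ is a single point $(b^\mu,u^\mu)$, where $u^\mu\in\Pi$ agrees with $b^\mu$ at the sites $-1$ and $0$. These points form a discretized braid, whose loops are those of $\mathbf b$ followed by those of $(u^\mu)$. By Lemma \ref{lem:braids}(i) its type is $\beta(\mathbf b)\,\square^m$.

\emph{Step 3: a degree argument.} Fix $T>0$. For $t\in[0,T]$ consider the conditions
\begin{equation}\label{eq:system}
z^\mu\in C_\mu,\qquad\Phi^tz^\mu\in C'_\mu,\qquad\mu=1,\dots,k.
\end{equation}
For each $\mu$ the unknowns are $(x,v,x',w)\in D^-_\mu\times V\times D^+_\mu\times(V^0\oplus V^+)$, a space of dimension $d+e+2$. The equations are $\Phi^t(x,g(v))=(x',g'(w))$ and the two linear conditions in the definitions of $C_\mu$ and $C_\mu'$. Their number is also $d+e+2$.

Since $W$ decreases along the flow and $c_+-c_-<\eta$, no solution has $x\in\partial D_\mu^-$ or $x'\in\partial D^+_\mu$.

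The solutions are also bounded. Indeed, for $u=g(v)$, \eqref{eq:concat} and \eqref{eq:levels} give $(x_0-u_0)^2\le c_+-c_-$ and $W_G(u)\ge c_-$. The first inequality bounds $u_{-1}$ and $u_0$. As $u^+$ is bounded, the second bounds the $V^-$-component of $u$. Together they bound the $V^0$-component. The other unknowns are then bounded because $t\le T$.

For $t=0$, deform $g$ and $g'$ linearly to the inclusions. Along this deformation every solution has $x=x'=b^\mu$ and stays bounded, as in Step 2. The final system is affine and non-singular. So the Brouwer degree of the full system is $\pm1$. By the Leray--Schauder continuation principle, there is a connected set $\mathcal S$ of solutions $(t,\mathbf z)$ of \eqref{eq:system} that meets both $t=0$ and $t=T$.

\emph{Step 4: the braid type.} Let $(t,\mathbf z)\in\mathcal S$ with $t>0$, and put $\delta(s)=\Phi^sz^\mu-\Phi^sz^\nu$. For $0<s<t$, \eqref{eq:comp} and \eqref{eq:laps} give
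\[
\ell^+(\delta(s))\le\ell^-(\delta(0))\le L_{\mu\nu}+2m\le\ell^+(\delta(t))\le\ell^-(\delta(s)).
\]
So $\Phi^s\mathbf z$ is a discretized braid for $0<s<t$. Together with Step 2, this shows that $(t,\mathbf z)\mapsto\beta(\Phi^{t/2}\mathbf z)$ is defined and locally constant on $\mathcal S$. Its value is therefore $\beta(\mathbf b)\square^m$.

Taking $t=T$, we obtain flow lines of this braid type on $(0,T)$. By \eqref{eq:levels}, $W$ decreases along each of them by less than $\eta$. Since $T$ is arbitrary, Proposition \ref{prop:compact} provides critical points of $W$ of type $\beta(\mathbf b)\square^m$. Lemma \ref{lem:dict}, applied to $F$ and to $G\circ F$, completes the proof.
\end{proof}

\begin{thm}\label{thm:entropy}
Topological entropy is lower semicontinuous on $\Ham$ with respect to the spectral metric.
\end{thm}

\begin{proof}
Let $0<h<\htop(F)$. Take $N$ and $B$ from Proposition \ref{prop:entropy}(ii), and take $\eta$ from Theorem \ref{thm:braid} for $F^N$ and $B$. Suppose that $\gamma(F'F^{-1})<\eta/N$. Conjugation invariance and the triangle inequality give $\gamma(F'^NF^{-N})<\eta$. So $F'^N$ has fixed points of braid type $\beta(F^N,B)$, and Proposition \ref{prop:entropy}(i) gives $N\htop(F')>Nh$.
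\end{proof}

In particular, a map of positive entropy is not a limit in the spectral metric of autonomous maps, or of any maps of zero entropy.

The strands of a lower sheet may cross fewer than $2m$ times, so the fixed points on it may be positively linked. This cannot be avoided. Humili\`ere, Le Roux and Seyfaddini \cite{HLS} define
\[
\mathcal N(F)=\inf_X\ \sup_{z\in X}\ \mathrm{action}(z),
\]
where $X$ ranges over the maximal unlinked sets of fixed points with non-positive rotation numbers. They prove that $\mathcal N=c_+$ for autonomous Hamiltonians, and raise the question of the general case. The answer is negative.

\begin{exm}\label{exm:N}
We use three twist maps. The function $h(x,X)=-\frac12x^2-xX$ generates the linear map $(x,y)\mapsto(y-x,-x)$, which has order $3$.

Let $\phi$ be a smooth function supported in $[-\frac12,\frac12]$, with $\phi(t)=1-t^2$ for $|t|\le\frac14$ and $0\le\phi\le\frac{15}{16}$ elsewhere. Put $v(t)=200\,\phi(t-1)+100\,\phi(t+1)$. Let $0\le\chi\le1$ be a compactly supported function that equals $1$ on $[-2,2]$ and satisfies $\sup|\chi'|\cdot\sup|v'|<\frac14$. The generating functions
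\[
h_0=h+v(x)\chi(X)+v(X)\chi(x),\qquad h_1=h+v(X)\chi(x),\qquad h_2=h
\]
define positive twist maps whose composition $F$ lies in $\Ham$. The actions of the fixed points of $F$ are the critical values of
\[
W=-\tfrac12(x_0+x_1+x_2)^2+v(x_0)\chi(x_1)+v(x_1)\chi(x_0)+v(x_2)\chi(x_1).
\]
As in Appendix \ref{app}, $W$ is a generating function for $F$, with the single fiber variable $x_1$. It is negative definite at infinity in this variable, so $c_+(F)=\max W$.

On the cube $[\frac34,\frac54]^3$ the function $W$ is strictly concave, with critical point $z=\frac{400}{403}(1,1,1)$, and $W(z)\ge W(1,1,1)=595.5$. Outside this cube $W\le587.5$. Hence $c_+(F)=W(z)$, and all other fixed points have action at most $587.5$.

Another critical point is $z'=-\frac{200}{203}(1,1,1)$. We argue as in Lemma \ref{lem:dict}, where the isotopy now makes one clockwise turn at infinity. Since $\ell(z-z')=0$, the fixed points $z$ and $z'$ have linking number $1$.

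The linearized recurrence at $z'$ is $\xi_{j-1}+\xi_{j+1}=-201\,\xi_j$. It has a solution $\xi_j=(-\kappa)^j$ with $\kappa>0$, which changes sign three times per period. So $z'$ has rotation number $1-\frac32<0$.

By Zorn's lemma, cf.\ \cite{HLS}, the point $z'$ and a fixed point far outside the support belong to one of the maximal sets $X$. This set cannot contain $z$. Therefore
\[
\mathcal N(F)\le587.5<595.5\le c_+(F).
\]
\end{exm}

\begin{rem}
Coefficients in $\zz_2$ are used in an essential way in Lemma \ref{lem:res}, both for the wall relation and for halving $\sigma\times\sigma$. We do not know whether Proposition \ref{prop:sheet} holds over other fields.
\end{rem}

\appendix
\section{Generating functions}\label{app}
We recall why $c_\pm(W)$ are the invariants of \cite{Vi}. Let $W$ be the action of a decomposition of $F$ with $F_{d-1}=R$. Regard $(x_0,x_{-1})$ as base variables and $x_1,\dots,x_{d-2}$ as fiber variables.

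A fiber critical point is an orbit segment from a point $(x,y)$, with $x=x_0$, to $F(x,y)=(X,Y)$, with $Y=-x_{-1}$. At such a point
\[
\partial W/\partial x_0=Y-y,\qquad\partial W/\partial x_{-1}=X-x.
\]
Thus $W$ generates the graph of $F$ under a standard linear identification of $\overline{\rr^2}\times\rr^2$ with $T^*\rr^2$. It is a version of Chaperon's broken geodesic function \cite{Ch}.

The restriction of $Q$ to the fiber is non-degenerate of index $2m-1$, and $W-Q$ has bounded gradient. Over base points outside a compact set there is a single fiber critical point. It lies on $V^0$ and has critical value $0$. After the usual fiberwise normalization, $W$ extends to a generating function quadratic at infinity over the compactified base $S^2$, cf.\ \cite{Vi,Tr}.

Viterbo's invariant $c_+(F)\ge0$ is the min-max value of the product of $[S^2]$ with the class of the negative space of the fiber. At positive levels, removing the fiber over infinity identifies the representatives of this class with spanning cycles. Hence $c_+(F)=c_+(W)$. Viterbo's duality formula states that $-c_-(F)$ is the corresponding min-max value for $-W$, which is $c_+(\bar W)$. Independence of the decomposition follows from the uniqueness theorem for generating functions \cite{Vi,Th}.

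\end{document}
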